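\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\crn}{cr}
\DeclareMathOperator{\pcr}{pcr}
\DeclareMathOperator{\ssqd}{ssqd}
\DeclareMathOperator{\conv}{conv}

\title{Adjacent crossings, pair crossing numbers, and good drawings on every point set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tutte took the view that crossings between adjacent edges are easily removed, and Pach and Tóth asked whether the way they are counted affects the crossing number or the pair crossing number. We show that ignoring such crossings can lower the ordinary crossing number on every closed surface other than the sphere. In the plane, we show that the three versions of the pair crossing number are pairwise different. In fact, two adjacent edges can be forced to cross arbitrarily many times in every drawing that minimizes the number of crossing pairs. We also solve a problem of Solé Pi: every graph $G$ with degrees $d_1,\dots,d_n$ has a straight-line drawing on \emph{any} $n$ points in general position with $O\big(\log^2 n\cdot(\pcr(G)+\sum d_i^2)\big)$ crossings.
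\end{abstract}

\section{Introduction}

All graphs are finite and simple. In a \textit{drawing}, vertices are distinct points and edges are simple arcs that contain no vertex in their interior. Two edges share finitely many interior points, all of them proper crossings, and no three edges cross at one point. Edges are \textit{adjacent} if they share an endpoint and \textit{independent} otherwise.

The \textit{crossing number} $\crn(G)$ is the minimum number of crossings in a plane drawing of $G$, and the \textit{pair crossing number} $\pcr(G)$ is the minimum number of pairs of edges that cross \cite{which}. Solé Pi \cite{solepi} proved that $\crn(G)=O(\pcr(G)^{3/2})$.

Tutte \cite{tutte} wrote that ``crossings of adjacent edges are trivial, and easily got rid of''. To test this principle, Pach and Tóth \cite{thirteen} introduced two further counting rules. Under \textit{Rule $+$} adjacent edges may not cross, and under \textit{Rule $-$} they cross for free. Adjacent edges never cross in a drawing that attains $\crn(G)$, so the resulting parameters are
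\[\pcr_-(G)\le\pcr(G)\le\pcr_+(G)\le\crn(G)\qquad\text{and}\qquad\crn_-(G)\le\crn(G).\]
They asked whether the rules make any difference.

For the odd crossing number they do, as Fulek, Pelsmajer, Schaefer and Štefankovič showed \cite{adjacent}. Fulek and Kynčl \cite{genus4} found a related failure of the strong Hanani--Tutte theorem in genus $4$. Both results exploit the freedom to cross independent edges an even number of times. We know of no earlier example, on any surface, in which the rules matter for $\crn$ or $\pcr$; see the survey \cite{survey} and the recent account in \cite{almasi}. The distinction is not merely formal. For instance, the improved crossing lemma of Ackerman and Schaefer \cite{ackerman} is proved for $\pcr_+$ only.

We write $\crn^\Sigma$ and $\crn_-^\Sigma$ for the analogous minima over drawings on a surface $\Sigma$. Our first result says that Tutte's principle fails for the ordinary count already on the torus and the projective plane.

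\begin{theorem}\label{thm:surface}
For every closed surface $\Sigma$ other than the sphere and every integer $p\ge1$, there is a graph $G$ with $\crn^\Sigma(G)\ge\crn_-^\Sigma(G)+p$.
\end{theorem}

For the pair crossing number the principle fails in the plane, and in a strong way.

\begin{theorem}\label{thm:pair}
For every integer $t\ge1$ there is a graph $G$ with
\[\pcr_-(G)<\pcr(G)<\pcr_+(G)\]
that has two adjacent edges which cross at least $t$ times in every drawing attaining $\pcr(G)$.
\end{theorem}

Thus the rules give three different pair crossing numbers. (Such a graph necessarily has $\pcr(G)<\crn(G)$ too; our concern here is the role of adjacent edges.) The theorem also shows that no fixed limit on the number of crossings per pair of edges can be imposed without changing $\pcr$.

Next we turn to straight-line drawings. Let $\ssqd(G)$ be the sum of the squared degrees of $G$. Given a point set $S$ with no three points collinear, a \textit{drawing of $G$ on $S$} maps the vertices injectively to $S$ and the edges to segments; here crossings are counted as crossing pairs of segments. Solé Pi \cite{solepi} showed that, for some large constant $C$, any $n^C$ points support a drawing of any $n$-vertex graph $G$ with $O(\log n\cdot(\pcr(G)+\ssqd(G)))$ crossings. He asked for the least $C$ that works when $\log n$ is relaxed to a polylogarithmic factor. The answer is $C=1$: no spare points are needed.

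\begin{theorem}\label{thm:points}
For every graph $G$ on $n$ vertices and every set $S$ of $n$ points in general position, there is a drawing of $G$ on $S$ with
\[O\big(\log^2 n\cdot(\pcr(G)+\ssqd(G))\big)\]
crossings.
\end{theorem}

One logarithmic factor is unavoidable, as is shown by drawing a square grid on points in convex position \cite{convex}.

Section \ref{sec:frames} reduces Theorems \ref{thm:surface} and \ref{thm:pair} to routing problems in small directed networks, which are solved in Section \ref{sec:adjacent}. Theorem \ref{thm:points} is proved in Section \ref{sec:points}, which can be read on its own. Section \ref{sec:further} lists what remains open.

\section{Weights, networks, and frames}\label{sec:frames}

The use of weighted edges, and of very heavy edges to fix part of a drawing, is standard. Pelsmajer, Schaefer and Štefankovič \cite{odd} used both devices to separate the odd crossing number from the crossing number.

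Let $H$ be a graph with positive integer edge weights $w$. The \textit{pair cost} of a drawing of $H$ is the sum of $w(e)w(f)$ over all unordered pairs of edges $e,f$ that cross. Let $G(H)$ be obtained by replacing each edge $e$ with $w(e)\ge2$ by $w(e)$ paths of length two. Edges of weight $1$ are kept.

A drawing of $H$ gives a drawing of $G(H)$: draw the paths side by side along each edge, with their middle vertices very close to one endpoint, which we may choose. The number of crossing pairs then equals the pair cost. The following converse holds on every surface.

\begin{lemma}\label{lem:weights}
Every drawing of $G(H)$ with $x$ crossing pairs contains a drawing of $H$ of pair cost at most $x$, in which each edge of weight $1$ is unchanged and each other edge is contained in one of its paths.
\end{lemma}

\begin{proof}
For every edge of $H$, choose one of its paths uniformly and independently, and take a simple arc inside it between the two endpoints. The probability that the arcs chosen for $e$ and $f$ cross, multiplied by $w(e)w(f)$, is at most the number of crossing pairs formed by an edge coming from $e$ and an edge coming from $f$. So the expected pair cost is at most $x$.
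\end{proof}

A \textit{network} is a connected acyclic directed graph $N$ embedded in a closed surface $\Sigma$, such that the incoming arcs are consecutive around every node. Each arc has a nonnegative integer \textit{toll}. Nodes of degree one are \textit{terminals}. The network comes with a set of \textit{wires}. These are distinct ordered pairs of terminals, each with a positive integer weight. A \textit{route} of a wire is a directed path from its first terminal to its second. A \textit{routing} selects a route for each wire. Its toll is the sum, over all wires, of the weight of the wire times the total toll of its route.

Consider a component of the intersection of two routes that contains no terminal. It is a path, possibly a single node, which the routes enter by two different arcs and leave by two different arcs. We call it a \textit{traversal} if one route joins the other from one side and leaves it towards the opposite side. Sides are taken in a thin disc around the component.

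\begin{lemma}\label{lem:frame}
For every network on $\Sigma$ and every $B\ge0$, there are an integer $L$ and a weighted graph $H$, containing the terminals as vertices and the wires as edges with their given weights, with the following properties.
\begin{enumerate}
\item[(a)] Any drawing of the wires closely along the routes of a routing extends to a drawing of $H$. The additional crossings are between independent edges, each pair crossing once, and they contribute $L$ plus the toll of the routing to the pair cost.
\item[(b)] Every drawing of $H$ on $\Sigma$ of pair cost at most $L+B$ determines a routing such that any two wires cross at least as many times as their routes have traversals. The crossing pairs that do not consist of two wires contribute $L$ plus the toll of this routing.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace each node of degree greater than three by a tree that merges the incoming arcs, followed by one arc, followed by a tree that branches into the outgoing arcs. Give the new arcs toll $0$. Since the incoming arcs are consecutive, this can be done in a small disc, and it preserves routes, tolls and traversals. So we may assume that all degrees are at most three. Subdivide every arc many times, keeping its toll on one of the pieces.

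Thicken $N$ to a surface $R\subset\Sigma$ made of one triangle for each node, with two triangles glued along a side whenever their nodes are joined by an arc. Call these common sides \textit{gates}. Along each subdivided arc, let the triangles form a zigzag strip. Every vertex then lies on the boundary of $R$ and in boundedly many triangles. As the strips are long, the graph of $R$ is simple and its only $3$-cycles are the given triangles. Identify each terminal with the vertex of its triangle opposite to the gate.

Extend $R$ to a simplicial triangulation $T$ of $\Sigma$ as follows. Along each boundary cycle $v_1\dots v_r$ of $R$, attach an annulus with new vertices $u_1,\dots,u_r$, joining $u_i$ to $v_i$, $v_{i+1}$ and $u_{i+1}$. Then triangulate the remaining surface without subdividing its boundary. Every gate lies in exactly two $3$-cycles of $T$. The edges of $T$ that are not gates are called \textit{walls}.

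Choose integers $h(x)$, one for each node, that strictly increase along arcs. For a large integer $M$, give the gate of an arc $xy$ the weight
\[M\big(h(y)-h(x)\big)+\operatorname{toll}(xy),\]
and give each wall the weight $M^2$. Let $H$ consist of $T$ and the wires, and put
\[L=M\sum_{\text{wires }(x,y)}w(x,y)\big(h(y)-h(x)\big).\]
Since $L$ is linear in $M$, we can choose $M>B$ with $M^2>L+B$. A wire that follows a route crosses exactly the gates of that route, once each, which proves (a).

Now take a drawing of pair cost at most $L+B$. No two edges of $T$ cross and no wire crosses a wall, since either event costs at least $M^2$. In particular, $T$ is embedded.

We claim that the triangles of $R$ are faces of this embedding. By Euler's formula, the Euler characteristics of the faces sum to $2|E(T)|/3$, as they do in the original triangulation. Every face has Euler characteristic at most $1$ and boundary length at least $3$. Hence every face is a disc bounded by a $3$-cycle. The two faces at a gate are therefore bounded by the two $3$-cycles containing it, which proves the claim. It follows that the wires are drawn inside a copy of $R$.

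The gates crossed by a wire $(x,y)$ correspond to a connected subgraph of $N$ containing $x$ and $y$. The sum of the $h$-differences over its arcs is at least $h(y)-h(x)$, with equality only if the subgraph is a directed path from $x$ to $y$. Any excess would raise the pair cost to at least $L+M>L+B$. So these subgraphs form a routing, and the gates contribute $L$ plus its toll.

Finally, the triangles of a traversal form a disc. Each of the two wires has a subarc in this disc from the gate by which its route enters to the gate by which it leaves. The ends of these subarcs alternate along the boundary, so the subarcs cross. Different traversals of the same two routes give discs with disjoint interiors. This proves (b).
\end{proof}

\section{Adjacent crossings matter}\label{sec:adjacent}

We describe the positions of the arcs around a node by compass directions. Tolls that are not mentioned are $0$.

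\begin{proof}[Proof of Theorem \ref{thm:surface}]
Draw a directed path $s,0,1,2,3,s'$ from west to east, and call it the \textit{axis}. Add an arc that enters node $1$ from a terminal $u$ to its north, and an arc that leaves node $2$ for a terminal $v$ to its north. Add arcs $0\to2$ and $1\to3$ south of the axis, each with toll $p$. These two arcs cross once. Removing the crossing by a handle or a crosscap gives a network on $\Sigma$.

There are three wires: $e=(s,s')$ of weight $1$, and $f=(s,v)$ and $g=(u,s')$ of weight $3p$. Apply Lemma \ref{lem:frame} with $B=6p^2+p$ and let $G=G(H)$.

Route $f$ through $0\to2$, route $g$ through $1\to3$, and route $e$ along the axis. The toll is $6p^2$. The only crossings between wires are those of $e$ with $g$ at node $1$ and with $f$ at node $2$. When passing to $G$, put the middle vertices of the paths for $f$ near $v$, and those for $g$ near $u$. These crossings are then between adjacent edges of $G$, so
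\[\crn_-^\Sigma(G)\le L+6p^2.\]

Suppose that $\crn^\Sigma(G)<L+6p^2+p$. By Lemmas \ref{lem:weights} and \ref{lem:frame}, some drawing of $H$ has pair cost less than $L+6p^2+p$ and determines a routing. The wires $f$ and $g$ do not cross, since that would cost $9p^2$. Consider their possible routes.
\begin{itemize}
\item If both use the arc $1\to2$, then $g$ joins $f$ from the north at node $1$, and $f$ leaves $g$ towards the north at node $2$. This is a traversal.
\item If only $f$ uses $1\to2$, there is a traversal at node $1$.
\item If only $g$ uses $1\to2$, there is a traversal at node $2$.
\end{itemize}
So neither uses $1\to2$, and together they pay a toll of $6p^2$. Now $e$ either pays a toll of $p$, or follows the axis and crosses $g$ at a cost of $3p$. Both cases are contradictions.
\end{proof}

For Theorem \ref{thm:pair} we use the following planar \textit{block}. It has nodes $1,\dots,7$ on an axis directed from west to east, with an \textit{axis entrance} into node $1$ and an \textit{axis exit} out of node $7$. Node $4$ also has a \textit{diagonal entrance} from the southeast and a \textit{diagonal exit} to the northwest. There are four further arcs, and three wires $X,Y,Z$, each with two terminals of its own.

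\begin{center}
\begin{tabular}{c|ccc}
arc & leaves & enters & toll\\\hline
$\alpha$ & $1$, north & $5$, south & $2$\\
$\beta$ & $2$, south & $4$, south & $9$\\
$\beta'$ & $4$, north & $6$, north & $9$\\
$\alpha'$ & $3$, north & $7$, south & $2$
\end{tabular}
\qquad
\begin{tabular}{c|ccc}
wire & starts at & ends at & weight\\\hline
$X$ & $1$, south & $5$, north & $30$\\
$Y$ & $2$, north & $6$, south & $30$\\
$Z$ & $3$, south & $7$, north & $30$
\end{tabular}

\medskip
\begin{tikzpicture}[scale=1.05,>=stealth]
\draw[->] (0.35,0)--(7.65,0);
\draw[->,dashed] (4.55,-0.55)--(3.45,0.55);
\draw (1,-0.5)--(1,1)--(0,1)--(0,-1.6)--(5,-1.6)--(5,0.5);
\draw (3,-0.5)--(3,1.6)--(8,1.6)--(8,-1)--(7,-1)--(7,0.5);
\draw (2,0.5)--(2,-1)--(4,-1)--(4,1)--(6,1)--(6,-0.5);
\foreach \i in {1,...,7}{\fill (\i,0) circle (1.6pt);
  \node[below left] at (\i,0) {\scriptsize $\i$};}
\foreach \x/\y/\n in {1/-0.5/X,5/0.5/X,2/0.5/Y,6/-0.5/Y,3/-0.5/Z,7/0.5/Z}
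  {\draw[fill=white] (\x,\y) circle (2pt);
   \node[right] at (\x,\y) {\small $\n$};}
\node[above] at (1,-1.6) {$\alpha$};
\node[below] at (7,1.6) {$\alpha'$};
\node[below] at (3,-1) {$\beta$};
\node[above] at (5,1) {$\beta'$};
\end{tikzpicture}
\end{center}

A half-turn about node $4$, followed by reversing all arcs, is a symmetry of the block that exchanges $X$ and $Z$. The \textit{standard routes} send $X$ through $\alpha$, $Y$ through $\beta$ and $\beta'$, and $Z$ through $\alpha'$. They are pairwise disjoint. The next lemma shows that $Y$ cannot avoid its tolls without crossing another wire.

\begin{lemma}\label{lem:lock}
If no two of the routes of $X,Y,Z$ have a traversal, then $Y$ uses both $\beta$ and $\beta'$, $X$ uses $\alpha$ or $\beta$, and $Z$ uses $\alpha'$ or $\beta'$.
\end{lemma}

\begin{proof}
Suppose that $Y$ avoids $\beta$, so that it follows the axis from $2$ to $4$. If $Z$ uses $\alpha'$, there is a traversal at $3$. Otherwise $Z$ joins $Y$ from the right at $3$, and they reach $4$ together. There are three possibilities.
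\begin{itemize}
\item They take the same path from $4$ to $6$. Then $Z$ leaves $Y$ to the left at $6$.
\item $Z$ takes $\beta'$ and $Y$ takes the axis. Then $Z$ leaves $Y$ to the left at $4$.
\item $Y$ takes $\beta'$ and $Z$ takes the axis. Then node $6$ is a traversal.
\end{itemize}
Each case gives a traversal. So $Y$ uses $\beta$, and by symmetry it uses $\beta'$. Consequently $X$ cannot pass node $2$ along the axis, and $Z$ cannot pass node $6$ along the axis.
\end{proof}

A \textit{passage} is a directed path through the block from an entrance to an exit. Two passages are \textit{straight}: the axis, and the diagonal through node $4$. The \textit{price} of a passage is the sum of its tolls on $\alpha,\beta,\beta',\alpha'$, plus $30$ for each diagonal entrance or exit that it uses, plus $30$ for each standard route with which it has at least one traversal.

\begin{lemma}\label{lem:price}
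The straight passages have price $90$. Every other passage has price at least $92$.
\end{lemma}

\begin{proof}
The only passage with a diagonal entrance and a diagonal exit is straight. It traverses only $Y$, so its price is $90$.

Suppose that the entrance and exit are both on the axis. We show that all three standard routes are traversed. The passage either traverses $X$ at node $1$, or joins $X$ from the left along $\alpha$ and leaves it to the right at $5$. By symmetry it traverses $Z$. If it passes node $2$ or node $6$ along the axis, it traverses $Y$ there. Otherwise it uses both $\beta$ and $\beta'$, joining $Y$ from the right at $2$ and leaving it to the left at $6$. So the price is $90$ plus the tolls, and the tolls are at least $2$ unless the passage is straight.

By symmetry, it remains to consider a passage from the axis entrance to the diagonal exit. If it follows the axis up to node $4$, it traverses $X,Y,Z$ and has price $120$. Otherwise it uses $\beta$. It then traverses $X$ at $1$, joins $Y$ from the right at $2$, and leaves $Y$ to the left at $4$. Its price is $99$.
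\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
The two entrances of the block lie in one face, and the two exits lie in another. Hence the block can be drawn on an annulus, with the entrances on one boundary circle and the exits on the other. Glue $t$ such annuli in a row, joining each axis exit to the next axis entrance and each diagonal exit to the next diagonal entrance. Cap both ends with discs.

In the first disc, place a terminal $s$ with an arc to a node that branches into the two entrances of the first block. In the other disc, let the last axis exit end at a terminal $u$ and the last diagonal exit at a terminal $v$. Give toll $60$ to each diagonal arc between two blocks, and toll $30$ to the first and last diagonal arcs. Thus each use of a diagonal entrance or exit accounts for a toll of exactly $30$.

In addition to the $3t$ wires of the blocks, take wires $e=(s,u)$ and $f=(s,v)$ of weight $1$. Apply Lemma \ref{lem:frame} to this network on the sphere with $B=840t+1$, and let $G=G(H)$.

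Use the standard routes in every block, and send $e$ along the axes and $f$ along the diagonals. Each block contributes $30(2+9+9+2)+90+90=840$, and the pair $\{e,f\}$ contributes $1$. Since $e$ and $f$ are adjacent edges of $G$,
\begin{equation}\label{eq:upper}
\pcr(G)\le L+840t+1\qquad\text{and}\qquad\pcr_-(G)\le L+840t.
\end{equation}

Now take any drawing of $G$ with at most $L+840t+1$ crossing pairs. Lemmas \ref{lem:weights} and \ref{lem:frame} give a drawing of $H$, with the same curves for $e$ and $f$, and a routing. Each of $e,f$ makes one passage through every block. Let $c_j$ be the sum of
\begin{itemize}
\item the weighted tolls paid inside block $j$, including $30$ for each use of its diagonal entrance or exit, and
\item the pair costs of the wires $X,Y,Z$ of block $j$ with one another and with $e$ and $f$.
\end{itemize}
Nothing is counted twice, so $\sum_jc_j\le840t+1$.

If two of $X,Y,Z$ cross, then $c_j\ge900$. If they do not cross but their routes are not all standard, Lemma \ref{lem:lock} gives $c_j\ge30(9+9+9+2)=870$. If their routes are standard, Lemma \ref{lem:price} gives $c_j\ge840$, and $c_j\ge842$ unless both passages are straight. It follows that $e$ and $f$ pass straight through every block.

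As $e$ ends at $u$ and $f$ ends at $v$, the wire $e$ follows all the axes and $f$ follows all the diagonals. Their routes have a traversal at node $4$ of each block, so $e$ and $f$ cross at least $t$ times. In particular, the drawing has at least $L+840t+1$ crossing pairs.

Thus $\pcr(G)=L+840t+1$, and $e$ and $f$ cross at least $t$ times in every drawing that attains this value. This gives $\pcr_+(G)>\pcr(G)$, while \eqref{eq:upper} gives $\pcr_-(G)<\pcr(G)$.
\end{proof}

\section{Good drawings on every point set}\label{sec:points}

We partition the graph and the point set simultaneously. Splitting a graph while balancing the edges that leave each part goes back to Bhatt and Leighton \cite{bhatt}. Refining a point partition level by level, using cuttings that are sensitive to the number of intersections, is an idea of Chan \cite{chan}. Here the cuttings are taken with respect to the drawing under construction, so its own number of crossings controls the next step.

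We use two known results. The \textit{cutwidth} of a graph is the least $\ell$ for which the vertices can be ordered so that at most $\ell$ edges leave any initial segment.

\begin{theorem}[Solé Pi \cite{solepi}]\label{thm:cw}
The cutwidth of every graph $G$ is $O\big(\sqrt{\pcr(G)+\ssqd(G)}\big)$.
\end{theorem}

\begin{theorem}[de Berg and Schwarzkopf \cite{cuttings}]\label{thm:cut}
Given $m$ segments with $x$ intersecting pairs and $1\le\rho\le m$, the plane can be divided into $O(\rho+x\rho^2/m^2)$ possibly unbounded trapezoids, the interior of each meeting at most $m/\rho$ of the segments.
\end{theorem}

Call a family of subsets of $S$ \textit{separated} if their convex hulls are pairwise disjoint.

\begin{lemma}\label{lem:cut}
Give the segments spanned by $S$ nonnegative rational weights, and let $P\subseteq S$ and $r\ge1$. Let $W$ be the total weight of the segments meeting $\conv P$. Let $X$ be the sum of the products of the weights over pairs of distinct segments that meet at a point of $\conv P$. Then $P$ has a separated partition into $O(r)$ sets such that, for each of these sets $P'$, the segments that meet $\conv P'$ and have no endpoint in $P$ weigh at most $W/r+\sqrt{X/r}$ in total.
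\end{lemma}

\begin{proof}
Let $\rho=\min(r,W\sqrt{r/X})$, with $\rho=r$ if $X=0$. If $W=0$ or $\rho<1$, the trivial partition works. Otherwise, scale the weights to large integers. Clip the segments meeting $\conv P$ to a small convex neighborhood of $\conv P$, and replace each by as many disjoint, slightly perturbed copies as its weight. At most $X$ pairs of copies intersect.

Theorem \ref{thm:cut} gives $O(r)$ trapezoids, each met by at most $W/\rho\le W/r+\sqrt{X/r}$ copies. Partition $P$ according to these trapezoids, breaking ties by an arbitrarily small perturbation of the points. By general position, the perturbations affect neither the disjointness of the convex hulls nor whether a segment with no endpoint in $P$ meets one of them.
\end{proof}

Assume that $G=(V,E)$ has an edge, and fix a drawing that attains $\pcr(G)$. Let $a(v)$ be $\deg(v)^2$ plus the number of crossing pairs that contain an edge incident to $v$. Write $a(U)=\sum_{v\in U}a(v)$ and $K=a(V)$. Then $K\le4(\pcr(G)+\ssqd(G))$, and by Theorem \ref{thm:cw} every induced subgraph $G[U]$ has cutwidth $O(\sqrt{a(U)})$.

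In a \textit{partial placement}, some vertices are placed on distinct points of $S$. The other vertices are partitioned into nonempty \textit{parts} $V_1,\dots,V_t$, and the other points into a separated family $S_1,\dots,S_t$, with $|V_i|=|S_i|$. An edge is \textit{outer} unless both of its ends lie in the same part. For a constant $D$ to be fixed below, the partial placement has \textit{scale} $\tau$ if
\begin{enumerate}
\item[(i)] $a(V_i)\le\tau$ for every $i$;
\item[(ii)] at most $D\sqrt\tau$ outer edges have an end in any given $V_i$;
\item[(iii)] $t\le20K/\tau$.
\end{enumerate}

Each outer edge $e$ defines a random segment $\xi_e$. A placed end stays at its point, and an end in $V_i$ goes to an independent uniform point of $S_i$. Let the segments $\xi'_e$ be independent copies. Define
\[X=\sum_{e,f}\Pr[\xi_e\cap\xi'_f\ne\emptyset],\qquad
W_i=\sum_e\Pr[\xi_e\cap\conv S_i\ne\emptyset],\qquad
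Y=\sqrt\tau\sum_iW_i,\]
where $e$ and $f$ range over the outer edges, and $e=f$ is allowed.

\begin{lemma}\label{lem:refine}
There are absolute constants $b>1$, $D$ and $C$ such that every partial placement of scale $\tau$ has a random refinement of scale $\tau'=\tau/b$ whose parameters satisfy
\[\mathbb E X'\le X+C(Y+K),\qquad\mathbb E Y'\le\tfrac12Y+C\big(\sqrt{KX}+K\big).\]
\end{lemma}

\begin{proof}
Let $b$ be a large constant and $r=b^{3/4}$. We refine each part independently.

\medskip\noindent\textit{Ordering the vertices.}
For $v\in V_i$, let $o(v)$ be the number of outer edges at $v$, and put
\[\mu(v)=\frac{a(v)}{\tau'}+\frac{2o(v)}{D\sqrt{\tau'}},\qquad m_i=\frac{a(V_i)}{\tau'}+2\sqrt b.\]
By (i) and (ii), $\mu(V_i)\le m_i\le3b$. Call $v$ \textit{heavy} if $\mu(v)>1/10$. There are at most $30b$ heavy vertices in $V_i$, and we reset $\mu$ to $0$ on them. Let $q_i=\lceil|V_i|/(10m_i)\rceil$.

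Start with an ordering that attains the cutwidth of $G[V_i]$. We claim that it can be cut into $O(b)$ intervals and rearranged so that any $q_i$ cyclically consecutive vertices have total $\mu$-weight at most $1$.

This is clear if $q_i=1$. Otherwise let $\nu$ be the uniform measure on $V_i$ with the same total as $\mu$, so that $\nu(v)\le1/10$. Cut the ordering greedily into $O(b)$ intervals on which both measures are at most $1/10$. Rearrange the intervals so that the partial sums of $\mu-\nu$ at their ends lie in $[-1/10,1/10]$. To do this, always append an interval whose sign is opposite to that of the current sum, or any interval if that sum is zero. All partial sums then lie in $[-1/5,1/5]$. A cyclic interval of $q_i$ vertices has $\nu$-weight at most $1/5$, and hence $\mu$-weight at most $3/5$. This proves the claim.

\medskip\noindent\textit{Grouping the points.}
Weight each segment spanned by $S$ by the expected number of the $\xi_e$ that equal it. Apply Lemma \ref{lem:cut} to $S_i$, and write $X_i$ for the corresponding weight of intersecting pairs. Distinct segments share at most one point and the $S_i$ are separated, so $\sum_iX_i\le X$.

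Split the resulting sets by parallel lines into \textit{groups} of at most $q_i$ points. This produces at most $10m_i+O(r)$ separated groups, which is at most $31b$ for large $b$.

\medskip\noindent\textit{The refinement.}
List the points of $S_i$ group by group, in a uniformly random order within each group. Match this list with the rearranged ordering of $V_i$ by a uniformly random cyclic shift. Place each heavy vertex on its matched point. The remaining points of each group, if any, form a new point set, and the vertices matched with them form its part.

Every vertex of $V_i$ is matched with a uniform point of $S_i$. Conditionally on the refinement, an unplaced vertex is matched with a uniform point of its new set. Therefore, averaged over the refinement, the segment of each old outer edge has the same distribution as before.

A new outer edge inside $V_i$ either crosses one of $O(b)$ cuts in the original ordering or is incident to a heavy vertex. All degrees in $V_i$ are at most $\sqrt\tau$. So there are at most $cb\sqrt\tau$ such edges, where $c$ is an absolute constant independent of $b$ and $D$. Set $D=2cb^{3/2}$.

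Each new part has $\mu$-weight at most $1$. This gives (i) at scale $\tau'$, and shows that at most $D\sqrt{\tau'}/2$ old outer edges meet the part. The new outer edges contribute at most $cb\sqrt\tau=D\sqrt{\tau'}/2$ more, so (ii) holds. For large $b$, the number of new parts is at most
\[\frac{10K}{\tau'}+\big(20\sqrt b+O(r)\big)t\le\frac{10K}{\tau'}+\frac b2\cdot\frac{20K}{\tau}=\frac{20K}{\tau'},\]
which is (iii).

\medskip\noindent\textit{The two estimates.}
From here on, implicit constants may depend on $b$. Consider a group inside $S_i$. Only $O(\sqrt\tau)$ outer edges, old or new, have an end in $V_i$. New outer edges inside other parts cannot meet its convex hull. By Lemma \ref{lem:cut}, the expected contribution of all remaining outer edges is at most $W_i/r+\sqrt{X_i/r}$. Summing over the groups and using the Cauchy--Schwarz inequality,
\[\mathbb E Y'\le31b\sqrt{\tau'}\Big(\frac1r\sum_iW_i+\sqrt{\frac{tX}{r}}+O(t\sqrt\tau)\Big)
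\le31b^{-1/4}Y+O\big(\sqrt{KX}+K\big),\]
since $t\tau\le20K$. We take $b$ large enough that $31b^{-1/4}\le1/2$.

To bound $X'$, we distinguish three kinds of pairs. If two old outer edges do not have ends in a common part, their refinements are independent, so their expected contribution is unchanged. There are at most $tD^2\tau=O(K)$ other pairs of old outer edges. Finally, each of the $O(\sqrt\tau)$ new outer edges inside $V_i$ lies in $\conv S_i$, and the expected number of outer edges meeting this hull is $W_i+O(\sqrt\tau)$. Pairs involving a new edge therefore contribute $O\big(\sqrt\tau\sum_iW_i+t\tau\big)=O(Y+K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}]
Start with the single part $V$ and the point set $S$. This partial placement has scale $K$, and $X=Y=0$. Apply Lemma \ref{lem:refine} repeatedly, and let $x_j$ and $y_j$ be the expectations of $X/K$ and $Y/K$ after $j$ steps. By Jensen's inequality,
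\[x_{j+1}\le x_j+C(y_j+1),\qquad y_{j+1}\le\tfrac12y_j+C(\sqrt{x_j}+1).\]
We may assume that $C\ge1$. With $A=2C^2$, induction gives $x_j\le A^2j^2$ and $y_j\le4CAj$.

After $j=O(\log K)=O(\log n)$ steps the scale is less than $1$. By (i), every unplaced vertex is then isolated, and we put these vertices on the unused points. All edges are now fixed segments, so the number of crossings is at most $X$. Its expectation is $O(K\log^2n)$, and some outcome attains this bound.
\end{proof}

\section{Further research}\label{sec:further}

Theorem \ref{thm:surface} leaves out the most familiar surface. Its network needs a handle or a crosscap to keep two arcs apart, and we have not found a planar substitute.

\begin{problem}
Is $\crn_-(G)=\crn(G)$ for every graph $G$ in the plane?
\end{problem}

The gaps in Theorems \ref{thm:surface} and \ref{thm:pair} are tiny compared with the number $L$ of crossings spent on the frame. In particular, our constructions do not decide whether $\crn(G)=O(\pcr(G))$. We suspect that this bound holds, but we have not been able to prove it.

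Finally, the best possible factor in Theorem \ref{thm:points} lies between $\log n$ and $\log^2n$.

\begin{problem}
Are there $n$-vertex planar graphs of bounded degree, and sets of $n$ points in general position, such that every drawing of the graph on the set has $\Omega(n\log^2n)$ crossings?
\end{problem}

\begin{thebibliography}{99}
\bibitem{ackerman} E. Ackerman and M. Schaefer. A crossing lemma for the pair-crossing number. In \textit{Graph Drawing 2014}, LNCS 8871, 222--233.
\bibitem{almasi} N. Almási and G. Tóth. Improvement of the Crossing Lemma for the odd-crossing number. arXiv:2610.25465, 2026.
\bibitem{cuttings} M. de Berg and O. Schwarzkopf. Cuttings and applications. \textit{Internat. J. Comput. Geom. Appl.} 5 (1995), 343--355.
\bibitem{bhatt} S. N. Bhatt and F. T. Leighton. A framework for solving VLSI graph layout problems. \textit{J. Comput. System Sci.} 28 (1984), 300--343.
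\bibitem{chan} T. M. Chan. Optimal partition trees. \textit{Discrete Comput. Geom.} 47 (2012), 661--690.
\bibitem{genus4} R. Fulek and J. Kynčl. Counterexample to an extension of the Hanani--Tutte theorem on the surface of genus 4. \textit{Combinatorica} 39 (2019), 1267--1279.
\bibitem{adjacent} R. Fulek, M. J. Pelsmajer, M. Schaefer and D. Štefankovič. Adjacent crossings do matter. \textit{J. Graph Algorithms Appl.} 16 (2012), 759--782.
\bibitem{thirteen} J. Pach and G. Tóth. Thirteen problems on crossing numbers. \textit{Geombinatorics} 9 (2000), 194--207.
\bibitem{which} J. Pach and G. Tóth. Which crossing number is it anyway? \textit{J. Combin. Theory Ser. B} 80 (2000), 225--246.
\bibitem{odd} M. J. Pelsmajer, M. Schaefer and D. Štefankovič. Odd crossing number and crossing number are not the same. \textit{Discrete Comput. Geom.} 39 (2008), 442--454.
\bibitem{survey} M. Schaefer. The graph crossing number and its variants: a survey. \textit{Electron. J. Combin.}, Dynamic Survey DS21.
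\bibitem{convex} F. Shahrokhi, O. Sýkora, L. A. Székely and I. Vrt'o. The gap between crossing numbers and convex crossing numbers. In \textit{Towards a Theory of Geometric Graphs}, Contemp. Math. 342, 2004.
\bibitem{solepi} O. Solé Pi. Pair crossing number, cutwidth, and good drawings on arbitrary point sets. arXiv:2211.03322, 2022.
\bibitem{tutte} W. T. Tutte. Toward a theory of crossing numbers. \textit{J. Combin. Theory} 8 (1970), 45--53.
\end{thebibliography}

\end{document}
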